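\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\G}{\mathbf G}\newcommand{\Lb}{\mathbf L}\newcommand{\M}{\mathbf M}
\newcommand{\T}{\mathbf T}\newcommand{\Cb}{\mathbf C}\newcommand{\Hb}{\mathbf H}
\newcommand{\Sb}{\mathbf S}\newcommand{\OO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\bl}{bl}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Br}{Br}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{conj*}{Conjecture}\newtheorem*{theo*}{Theorem}
\numberwithin{equation}{section}

\begin{document}
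\title{Auxiliary primes and the Alperin--McKay conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce the Alperin--McKay conjecture, for all finite groups and all primes $\ell\geq5$, from the blockwise Alperin weight conjecture, of which OpenAI has recently given a proof. For groups of Lie type we apply the weight conjecture at a second prime $r$, chosen so that the height zero characters of an $\ell$-block form a basic set for a union of $r$-blocks with abelian defect groups. A numerical reduction theorem lets this count replace the inductive condition. Since the case $\ell=2$ is known, only $\ell=3$ remains. There we treat the blocks with almost abelian defect groups.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Alperin--McKay conjecture}
Let $\ell$ be a prime. For an $\ell$-block $B$ we write $\Irr_0(B)$ for its set of characters of height zero, and $k_0(B)$ for their number.

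\begin{conj*}[Alperin--McKay]
If $B$ is an $\ell$-block of a finite group $X$ with defect group $D$, and $B_D$ is its Brauer correspondent in $N_X(D)$, then $k_0(B)=k_0(B_D)$.
\end{conj*}

Sp\"ath \cite{Sp} reduced this to the inductive Alperin--McKay (iAM) condition on simple groups. Ruhstorfer \cite{RuQ} verified that condition in type $A$ for $\ell\ge5$ and proved the conjecture for $2$-blocks with almost abelian defect groups. He later settled $\ell=2$ completely \cite{Ru2}, and Brough--Ruhstorfer \cite{BR} completed types $B$ and $C$ for $\ell\geq5$. The block-free version is a theorem of Cabanes--Sp\"ath \cite{CS}. To our knowledge the iAM-condition is open in general for types $D$ and $E$, and the conjecture has not been proved for any odd prime.

\subsection*{The weight conjecture}
Our starting point is the following result.

\begin{theo*}[OpenAI {\cite[Theorem 1.1]{OAI}}]
For every prime and every block $B$ of a finite group, the number $l(B)$ of irreducible Brauer characters of $B$ equals the number of conjugacy classes of $B$-weights.
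\end{theo*}

The paper \cite{OAI} is a preprint, and we use only this statement from it. It enters through Lemma \ref{weights} alone, so Theorems \ref{A} and \ref{D} may also be read as consequences of the weight conjecture. Theorems \ref{B} and \ref{C} do not depend on it.

By Kn\"orr--Robinson \cite{KR} and Kessar--Malle \cite{KM}, the weight conjecture gives the Alperin--McKay conjecture for abelian defect groups. We remove the restriction on the defect groups.

\begin{theo}[see Theorem \ref{main}]\label{A}
The Alperin--McKay conjecture holds for all $\ell$-blocks of all finite groups whenever $\ell\ge5$.
\end{theo}

The proof uses the classification of finite simple groups, the result of \cite{RuQ} for type $A$, and Breuer's computations \cite{Br} for the sporadic groups.

\subsection*{A numerical reduction}
The weight conjecture supplies only numbers, and we do not prove the iAM-condition. Instead we show that numbers suffice. Reductions of this kind for the weight conjecture go back to Puig \cite{Pu}.

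\begin{theo}[see Theorem \ref{reduction}]\label{B}
Let $S$ be a simple group whose Schur multiplier has order prime to $\ell$, and such that $\Out(S)$ has a cyclic central Sylow $\ell$-subgroup. In Sp\"ath's reduction theorem, the iAM-condition for $S$ may be replaced by an equality of numbers of height zero characters in the central extensions of almost simple groups with socle $S$.
\end{theo}

\subsection*{An auxiliary prime}
Macdonald \cite{Ma} described the characters of $\ell'$-degree of a symmetric group by removing hooks of length $\ell^m$, with $m$ as large as possible. In a group of Lie type over $\mathbb F_q$, removing such hooks is generalised Harish-Chandra theory for $d=e\ell^m$, where $e$ is the order of $q$ modulo $\ell$. By \cite{BMM,CE99} that theory describes the blocks for a prime $r$ dividing $\Phi_d(q)$. This suggests the following.

\begin{theo}[see Proposition \ref{aux}]\label{C}
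Let $\G$ be simple of type $B$, $C$, $D$ or $E$, and let $\ell\ge5$ be good for $\G$ and prime to $q$. Let $b$ be a quasi-isolated $\ell$-block of $\G^F$ with non-abelian defect groups. There are a prime $r$, a proper Levi subgroup $\M$, and an $\ell$-block $c$ of $\M^F$ inducing to $b$ and of the same defect, with the following property. The sets $\Irr_0(b)$ and $\Irr_0(c)$ are basic sets for unions of $r$-blocks with abelian defect groups, and these $r$-blocks have the same maximal Brauer pairs up to conjugacy.
\end{theo}

The weight conjecture at $r$ then compares $b$ with $c$, also in the presence of outer automorphisms. The bad prime $5$ for $E_8$ is treated separately.

\subsection*{The prime $3$}
We do not prove the conjecture for $\ell=3$. This prime is bad for all exceptional types and divides many Schur multipliers, so neither Theorem \ref{B} nor Theorem \ref{C} applies in general. We do record that the main theorem of \cite{RuQ} extends to it.

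\begin{theo}[see Proposition \ref{three}]\label{D}
For every prime, the Alperin--McKay conjecture holds for blocks with almost abelian defect groups.
\end{theo}

\section{Consequences of the weight conjecture}

\subsection{Notation}
We fix a large enough $\ell$-modular system $(\OO,K,k)$ with $k$ algebraically closed. Blocks are $\ell$-blocks unless another prime is named. We use \cite{Li,Na} for general block theory.

Let $N\lhd X$, and let $b$ be a block of $N$ with defect group $Q$. We write $b'$ for its Brauer correspondent in $N_N(Q)$. If $B$ is a block of $X$ covering $b$, then $B'$ is its Harris--Kn\"orr correspondent in $N_X(Q)$. The blocks $B$ and $B'$ have a common defect group and the same Brauer correspondent. We write $k_0(X\mid b)$ and $l(X\mid b)$ for the sums of $k_0(B)$ and $l(B)$ over all $B$ covering $b$.

Suppose that $b$ is $X$-stable and that $X/N$ has a normal Sylow $\ell$-subgroup $P$. Then the defect groups of $B$ map onto $P$. So for $\chi\in\Irr(B)$ lying over $\theta\in\Irr(b)$,
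\begin{equation}\label{height}
\chi\in\Irr_0(B)\iff\theta\in\Irr_0(b)\text{ and }\ell\nmid\chi(1)/\theta(1).
\end{equation}

\subsection{Abelian defect groups}
In this subsection $\ell$ is any prime. The arguments adapt those of \cite{KR}.

\begin{lemma}\label{weights}
If $Q$ is abelian, then $l(B)=l(B')$.
\end{lemma}
\begin{proof}
Let $D$ be a defect group of $B$ with $D\cap N=Q$. Up to conjugacy, the subgroup $R$ of a $B$-weight is a centric radical subgroup of $D$ in the fusion system of $B$. The group $N_Q(R)$ centralises $R\cap N$ and $R/(R\cap N)$. Its image therefore lies in the largest normal $\ell$-subgroup of the automiser of $R$. Hence $N_Q(R)\le R$, and so $Q\le R$.

Thus $R\cap N=Q$ and $N_X(R)\le N_X(Q)$. The same holds for $B'$-weights, so the classes of weights of $B$ and $B'$ correspond. Now apply the weight conjecture to both blocks.
\end{proof}

\begin{lemma}\label{abelian}
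If $Q$ is abelian, $b$ is $X$-stable and $X/N$ is a cyclic $\ell$-group, then $k_0(B)=k_0(B')$.
\end{lemma}
\begin{proof}
Let $(Q,e_Q)$ be a maximal $b$-Brauer pair and write $X=N\langle a\rangle$ with $a\in N_X(Q,e_Q)$. All characters of $b$ and $b'$ have height zero \cite{KM}. By \eqref{height} we must show that $a$ fixes equally many characters in both blocks.

Apply Brauer's permutation lemma to the generalised decomposition matrix. The number of fixed characters of $b$ equals the number of fixed classes of triples $(u,b_u,\varphi)$, where $(u,b_u)$ is a $b$-subsection and $\varphi\in\IBr(b_u)$. For both $b$ and $b'$, the classes of subsections correspond to the $N_N(Q,e_Q)$-orbits on $Q$.

If $a$ fixes the orbit of $u$, we may assume that it centralises $u$. The block $b_u$ has defect group $Q$ and Brauer correspondent $b'_u$. Apply Lemma \ref{weights} to the groups between $C_N(u)$ and $C_N(u)\langle a\rangle$. It shows that each subgroup of $\langle a\rangle$ has equally many orbits on $\IBr(b_u)$ and $\IBr(b'_u)$. These $\langle a\rangle$-sets are therefore isomorphic.
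\end{proof}

\subsection{Basic sets}
Let $r$ be a prime and $\mathcal B$ a union of $r$-blocks of $N$. A \emph{basic set} for $\mathcal B$ is a subset of $\Irr(\mathcal B)$ whose decomposition matrix is invertible over $\mathbb Z$. Part (a) below is a Conlon-type argument; compare \cite{Zh}.

\begin{lemma}\label{basic}
Let $X/N$ be an $r'$-group, and let $\cS$ be an $X$-stable basic set for $\mathcal B$.
\begin{enumerate}
\item[(a)] If $X/N$ has a normal subgroup of prime power order with cyclic quotient, then $|\Irr(X\mid\cS)|=l(X\mid\mathcal B)$.
\item[(b)] If the decomposition matrix of $\cS$ is unitriangular, then each $r$-block $B$ of $X$ over $\mathcal B$ contains exactly $l(B)$ members of $\Irr(X\mid\cS)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in X$, extend the $x$-invariant members of $\cS$ and $\IBr(\mathcal B)$ to $N\langle x\rangle$. On the $r$-regular elements of $Nx$ we have $\hat\theta=\sum_\varphi d^x_{\theta\varphi}\hat\varphi$, with $\varphi$ running over the invariant Brauer characters. Here $d^x_{\theta\varphi}$ is a sum of $d_{\theta\varphi}$ roots of unity whose orders divide that of $Nx$.

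Suppose that $N\le J\le X$ and that $d^x$ is invertible for all $x\in J$. Then $\Irr(J\mid\cS)$ restricts to a basis of the complex span of $\IBr(J\mid\mathcal B)$. Indeed, both spans are the $J$-fixed points in the direct sum of the spaces attached to the cosets.

In (b) there is a unique bijection $\theta\mapsto\varphi$ along non-zero decomposition numbers, so it is $X$-equivariant. Every $d^x$ is then triangular with roots of unity on the diagonal, and we take $J=X$.

In (a) let $J/N$ be the normal $t$-subgroup, with $t$ prime, and let $x\in J$. Modulo a prime over $t$, the matrix $d^x$ is the submatrix of $d$ indexed by invariant characters. The corresponding submatrix of $d^{-1}$ is its inverse modulo $t$, since non-trivial orbits contribute multiples of $t$. So $\Irr(J\mid\cS)$ and $\IBr(J\mid\mathcal B)$ afford the same permutation character of the cyclic group $X/J$. They are isomorphic $X/J$-sets, and Clifford theory gives the claim.
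\end{proof}

\section{A numerical reduction theorem}

\subsection{Comparing Clifford classes}
Let $b$ be a block of $N$ with defect group $Q$. Put $\cX=\Irr_0(b)$, $\cX'=\Irr_0(b')$ and $\cZ=\cX\sqcup\cX'$. Let $A$ be the stabiliser of $(b,Q)$ in $\Aut(N)$. Let $A[b]$ be the subgroup acting on $\OO Nb$ by inner automorphisms, and put $\bar A=A/A[b]$. The following construction is based on Dade's theory \cite{Da,Mu13}.

Each $\theta\in\cZ$ determines a simple component of $KN$ or $KN_N(Q)$. Consider the pairs $(u,a)$ in which $a\in A_\theta$, and $u$ is an element of that component which induces $a$ and has determinant in $\OO^\times$. Modulo $1+J(\OO)$ they form a central extension $\hat A_\theta$ of $A_\theta$ by $k^\times$. Likewise the pairs $(v,a)$ with $v\in(\OO Nb)^\times$ inducing $a$, taken modulo $1+J(Z(\OO Nb))$, form a central extension $\hat A[b]$ of $A[b]$ by $k^\times$.

There is an equivariant embedding $\hat A[b]\to\hat A_\theta$. For $\theta\in\cX$, project $v$ to the component of $\theta$. For $\theta\in\cX'$, note that $va^{-1}$ centralises $N$ in $\OO[N\rtimes A]$. Lift $\Br_Q(va^{-1})$ to an $N_N(Q)$-fixed element $v'a^{-1}$ with $v'\in\OO N_N(Q)b'$, and project $v'$. Different lifts give the same element of $\hat A_\theta$.

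For $\theta,\theta_0\in\cZ$, the fibre product of $\hat A_\theta$ and $\hat A_{\theta_0}$ modulo the diagonal copy of $\hat A[b]$ is a central extension. We denote its class by
\[
\delta(\theta,\theta_0)\in H^2(\bar A_\theta\cap\bar A_{\theta_0},k^\times).
\]

For a class $\alpha$ and commuting elements $x,y$, let $\alpha[x,y]$ be the commutator of lifts of $x$ and $y$, viewed as an $\ell'$-root of unity in $\OO$. For an $\ell'$-group $V$, the number of irreducible $\alpha$-projective characters is
\begin{equation}\label{pairs}
|V|^{-1}\sum_{xy=yx}\alpha[x,y].
\end{equation}

\subsection{Counting height zero characters}
For the rest of this section we consider simple groups $S$ with the following property.
\begin{enumerate}
\item[$(\dagger)$] The prime $\ell$ does not divide the order of the Schur multiplier of $S$, and $\Out(S)$ has a cyclic central Sylow $\ell$-subgroup $P_0$.
\end{enumerate}
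Thus $\Out(S)$ is the direct product of $P_0$ and an $\ell'$-group. Let $\hat S$ be the universal covering group of $S$.

Let $N\lhd X$ be perfect with $N/Z(N)\cong S^n$ and $C_X(N)=Z(X)$, and suppose that $X$ permutes the components of $N$ transitively. Let $b$ be an $X$-stable block of $N$ with defect group $Q\ne1$. It is a tensor product of blocks $b^{(i)}$ of $\hat S$, each having more than one character. An automorphism that is inner on $\OO Nb$ therefore fixes each factor. By the Krull--Schmidt theorem for bimodules, it is inner on each factor.

Let $X_0$ be the kernel of the action on the components. It contains the group $X[b]$ of elements acting on $\OO Nb$ by inner automorphisms. The group $X_0/N$ is a central extension of a subgroup of $\Out(S)^n$, so it is the direct product of an $\ell$-group and an $\ell'$-group. Let $N_1/N$ be the $\ell'$-part of $X[b]/N$.

The block idempotents of $X$ over $b$ lie in $\OO X[b]$ by \cite{Da}, and hence in $\OO N_1$. So an $X$-stable block $b_1$ of $N_1$ over $b$ is covered by a single block $B$.

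\begin{lemma}\label{count}
In this situation suppose that $X/N_1=P\rtimes E$, where $P$ is a Sylow $\ell$-subgroup. There are classes $\alpha_\theta\in H^2(E_\theta,k^\times)$, for $\theta\in\cZ^P$, such that $\alpha_\theta/\alpha_{\theta_0}=\delta(\theta,\theta_0)$ on $E_\theta\cap E_{\theta_0}$ and
\[
k_0(B)=\frac1{|E|}\sum_{\substack{x,y\in E\\xy=yx}}
\bigl|\Irr(P/[P,P])^{\langle x,y\rangle}\bigr|
\sum_{\theta\in\cX^{P\langle x,y\rangle}}\alpha_\theta[x,y].
\]
The same formula with $\cX'$ in place of $\cX$ gives $k_0(B')$.
\end{lemma}
\begin{proof}
Let $J/N$ be a Sylow $\ell$-subgroup of $X/N$. It is normal, because $X_0/N$ is a direct product as above and $[J,N_1]\le N$. We first show that each $\theta\in\cZ^P$ extends to $J$ or $N_J(Q)$, respectively.

We may factor out $Z(X)_\ell$. Since $Z(N)$ is an $\ell'$-group, $J$ is then determined by its outer action on $N$. So it is a quotient of a subgroup of $(\hat S.P_0)\wr S_n$ containing $\hat S^n$. As $P_0$ is cyclic, each tensor factor of $\theta$ extends to its stabiliser. Tensor induction gives the required extension, both globally and locally.

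Next, $\OO N_1b$ is the tensor product of $\OO Nb$ with a twisted group algebra of $N_1/N$. The reduction of the latter is described by $\hat A[b]$, and $\Br_Q$ identifies it with the corresponding algebra for $b'$. Thus $b_1$ and $b_1'$ correspond to one and the same simple module $\epsilon$ of this algebra. Each $\theta\in\cZ$ lies under exactly one character $\theta_1$ of $b_1$ or $b_1'$, and $\ell\nmid\theta_1(1)/\theta(1)$.

By the first step, the Clifford class of $\theta_1$ has trivial $\ell$-part when $\theta\in\cZ^P$. So it is inflated from a class $\alpha_\theta$ on $E_\theta$. This class is the obstruction to extending $\epsilon$ along the pull-back of $\hat A_\theta$. In a quotient of two such obstructions $\epsilon$ cancels, leaving $\delta(\theta,\theta_0)$ once the sign convention for $\delta$ is fixed.

By \eqref{height}, the height zero characters over $\theta_1$ correspond to the irreducible $\alpha_\theta$-projective characters of $(P/[P,P])\rtimes E_\theta$. There are none if $\theta\notin\cZ^P$. Apply \eqref{pairs} to the stabilisers in $E$ of the pairs $(\theta,\mu)$ with $\mu\in\Irr(P/[P,P])$, and sum over the orbits.
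\end{proof}

\subsection{The reduction}
We call $Y$ an \emph{$S$-group} if it has a normal quasi-simple subgroup $G_0$ with $G_0/Z(G_0)\cong S$ and $C_Y(G_0)=Z(Y)$. We say that $S$ is \emph{numerically good} if $k_0(B)=k_0(B')$ for every block $B$ of every $S$-group, where $B'$ is taken with respect to $G_0$.

\begin{lemma}\label{marks}
Let $S$ satisfy $(\dagger)$ and be numerically good, and let $b$ be a block of $\hat S$ of positive defect. Let $U=P_1\times\langle x,y\rangle\le\bar A$, where $P_1$ is an $\ell$-group and $x,y$ are commuting $\ell'$-elements. Then for $\theta_0\in\cZ^U$,
\begin{equation}\label{mark}
\sum_{\theta\in\cX^U}\delta(\theta,\theta_0)[x,y]=\sum_{\theta\in\cX'^U}\delta(\theta,\theta_0)[x,y].
\end{equation}
\end{lemma}
\begin{proof}
Put $V=\langle x,y\rangle$. We use induction on $|V|$.

Choose a finite central extension $\Pi$ of the preimage of $U$ in $A$ such that $\theta_0$ extends to $\hat S\rtimes\Pi$, or to $N_{\hat S}(Q)\rtimes\Pi$ if $\theta_0\in\cX'$. The centraliser of $\hat S$ acts in this extension by a linear character. Factoring out the kernel of that character gives an $S$-group $Y$. The extension of $\theta_0$ determines a stable block $b_1$ as in Lemma \ref{count}, with $E=V$ and $\alpha_{\theta_0}=1$. Pulling back a central extension of $V$, we may instead give $\alpha_{\theta_0}$ any prescribed value $\gamma\in H^2(V,k^\times)$.

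Let $\Delta(x',y')$ be the difference of the two sides of \eqref{mark} for $P_1\times\langle x',y'\rangle$. Since $V$ acts trivially on $P$, Lemma \ref{count} and the hypothesis give
\[
\sum_{x',y'\in V}\gamma[x',y']\,\Delta(x',y')=0\quad\text{for all }\gamma.
\]
By induction only generating pairs of $V$ contribute. For these, $\Delta(x',y')$ depends only on $x'\wedge y'\in\Lambda^2V$. As $\gamma$ runs through all characters of $\Lambda^2V$, Fourier inversion gives $\Delta(x,y)=0$.
\end{proof}

\begin{theorem}\label{reduction}
Let $n_0\ge1$. Suppose that every non-abelian simple group whose order is at most $n_0$ and divisible by $\ell$ either satisfies the iAM-condition, or satisfies $(\dagger)$ and is numerically good. Then the Alperin--McKay conjecture holds for every finite group whose non-abelian simple sections have order at most $n_0$.
\end{theorem}
\begin{proof}
Let $(X,B)$ be a counterexample with $|X:Z(X)|$ minimal, and let $D$ be a defect group of $B$. The reductions of Murai \cite{Mu04} and Sp\"ath \cite[\S\S6--7]{Sp} give the following.
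\begin{itemize}
\item The block $B$ covers a stable block of each normal subgroup.
\item We have $X=CN_X(D)$ for each non-central normal subgroup $C$.
\item There is a perfect normal subgroup $N$ with $N/Z(N)\cong S^n$, whose components are permuted transitively, such that $Q=D\cap N$ is non-central.
\item The simple group $S$ does not satisfy the iAM-condition.
\end{itemize}
So $S$ satisfies $(\dagger)$ and is numerically good. By minimality it suffices to prove $k_0(B)=k_0(B')$.

If $C=C_X(N)$ were non-central, then $CD\lhd X$. The normal $\ell$-subgroup $(CD\cap CN)/C$ of $S^n$ would be trivial, forcing $Q\le Z(N)$. Hence $C_X(N)=Z(X)$.

We also have $ND\lhd X$. The group $ND$ contains the normal Sylow $\ell$-subgroup of $X_0/N$, because the block $b$ of $N$ below $B$ is stable. Moreover $C_X(D)\le X_0$, since $Q$ meets every component. So $B$ is the only block covering a stable block of $X_0D$, and Fong's theorem gives $\ell\nmid|X:X_0D|$. Thus $ND/N$ is a normal Sylow $\ell$-subgroup of $X/N$, and Lemma \ref{count} applies.

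Fix commuting $x,y\in E$ and put $V=\langle x,y\rangle$ and $U=PV$. We may assume that there is some $\theta_0\in\cZ^U$. It remains to prove the equality \eqref{mark} for $b$ and $U$.

Choose one component $i$ in each $U$-orbit and let $U_i$ be its stabiliser. A $U$-invariant character $\theta$ is the same as a family of $U_i$-invariant characters $\theta^{(i)}$. The group $\hat A_\theta$ is built from tensor products of the pairs $(u,a)$ for the factors, together with the operators permuting the tensor factors. The embedding of $\hat A[b]$ is the tensor product of the embeddings for the factors.

Hence $\delta(\theta,\theta_0)$ is obtained by forming wreath products of the extensions $\delta_i=\delta(\theta^{(i)},\theta_0^{(i)})$ and pulling back along the monomial embedding $U\to\prod_iU_i\wr S_{|U:U_i|}$. This is the usual description of corestriction:
\[
\delta(\theta,\theta_0)=\prod_i\operatorname{cor}_{U_i}^U\delta_i.
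\]

Let $V_i$ be the image of $U_i$ in $U/P=V$. The class $\delta_i$ is inflated from $V_i$. Corestriction from $U_i$ to $PU_i$ therefore raises it to the power $\ell^{a_i}=|P:P\cap U_i|$. Let $x_i,y_i$ be the images of an oriented basis of the preimage of $V_i$ under the map $\mathbb Z^2\to V$ given by $x,y$. The transfer of $x\wedge y$ to $V_i$ is $x_i\wedge y_i$, since the fundamental class of a torus transfers to that of its connected cover. Consequently
\[
\delta(\theta,\theta_0)[x,y]=\prod_i\delta_i[x_i^{\ell^{a_i}},y_i].
\]
The elements $x_i^{\ell^{a_i}}$ and $y_i$ generate $V_i$. So each side of \eqref{mark} is the product of the corresponding sides for the blocks $b^{(i)}$ and the images of the groups $U_i$. These agree by Lemma \ref{marks}.
\end{proof}

\section{Height zero characters of groups of Lie type}\label{lie}

\subsection{Levi subgroups and blocks}
Let $\G$ be connected reductive with a Frobenius endomorphism $F$ over $\mathbb F_q$, where $q=p^f$. We write $G=\G^F$, and similarly for subgroups. Call a prime $\ell\ge5$, $\ell\neq p$, \emph{admissible} if it is good for $\G$ and does not divide the orders of the component groups of $Z(\G)$ and $Z(\G^*)$. This property passes to Levi subgroups.

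Let $\ell$ be admissible and let $e$ be the order of $q$ modulo $\ell$. Call a Levi subgroup \emph{$\ell$-local} if it is the centraliser of a product of $\Phi_{e\ell^j}$-tori, $j\ge0$. These are the centralisers in $\G$ of the abelian $\ell$-subgroups of $G$, and they satisfy $\Lb=C_\G(Z(L)_\ell)$; see \cite[\S13.2]{CE04}. In particular $c^G$ is defined for each block $c$ of $L$.

For an $\ell$-element $u$, let $d^u$ denote the generalised decomposition map. It commutes with Lusztig restriction \cite[Theorem 21.4]{CE04}. The set $\cE(G,\ell')$ is a basic set \cite{Ge}. Part (a) below is essentially due to Cabanes--Enguehard \cite[\S2]{CE99}, and it holds for every choice of parabolic subgroup.

\begin{lemma}\label{levi}
Let $\Lb$ be $\ell$-local.
\begin{enumerate}
\item[(a)] For $\lambda\in\Irr(L)$, all constituents of $R_\Lb^\G\lambda$ lie in $\bl_\ell(\lambda)^G$.
\item[(b)] If $c$ is a block of $L$ and $\chi\in\Irr_0(c^G)$, then ${}^*R_\Lb^\G\chi$ has a constituent in $c$, for a suitable parabolic subgroup.
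\end{enumerate}
\end{lemma}
\begin{proof}
(a) We use induction on $\dim\G$ and assume $\Lb\ne\G$. Let $\phi$ be a class function in a block $b$. By Brauer's second main theorem, it suffices to show that $d^v\,{}^*R_\Lb^\G\phi$ lies in blocks inducing to $b$, for each $\ell$-element $v\in L$.

If $v\notin Z(\G)$, this follows from the commutation formula, the second main theorem, and induction applied to $C_\G(v)$. If $v\in Z(\G)$, write $d^v\phi=d^1\phi'$ with $\phi'$ in the span of $\Irr(b)\cap\cE(G,\ell')$. Choose $u\in Z(L)_\ell\setminus Z(\G)$. Then $u$ acts trivially in all characters of $\cE(L,\ell')$. So $d^v\,{}^*R_\Lb^\G\phi=d^u\,{}^*R_\Lb^\G\phi'$, and we are in the first case.

(b) Put $Z=Z(L)_\ell$. Choose a maximal Brauer pair containing $(Z,c)$ and a corresponding source idempotent $i$. Then $\Br_Z(i)\in kLc$, and $\ell\nmid\chi(i)$ since $\chi$ has height zero.

For $u\in Z$ put $\Lb_1=C_\G(u)$, and lift $\Br_{\langle u\rangle}(i)$ to an idempotent $i_1\in(\OO L_1)^Z$. By Puig's formula for generalised decomposition numbers, $\phi(ui)$ is the value of $d^u\phi$ on $i_1$. For every generalised character $\phi$ we obtain
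\[
\phi(i)\equiv\phi(ui)=({}^*R_{\Lb_1}^\G\phi)(ui_1)\equiv({}^*R_{\Lb_1}^\G\phi)(i_1)\pmod{J(\OO)}.
\]
Repeat this for a generating sequence of $Z$. We find that ${}^*R_\Lb^\G\chi$ does not vanish on an idempotent of $\OO Lc$.
\end{proof}

\subsection{Cyclotomic defects}
Let $\chi\in\cE(G,y)$ and put $\Cb=C^\circ_{\G^*}(y)$. Let $\chi_u$ be a unipotent character of $C$ in the orbit attached to $\chi$ by Jordan decomposition. Define $c_i(\chi)=c_i(\chi_u)$ to be the multiplicity of $\Phi_i$ in the order polynomial of $\Cb$ divided by the degree polynomial of $\chi_u$. For a torus $\T$, let $\rk_i\T$ be the multiplicity of $\Phi_i$ in its order polynomial. We use the following facts; see \cite{BMM} and \cite[Chapters 2 and 4]{GM}.

First, the denominators of unipotent degree polynomials involve only bad primes. So for admissible $\ell$ the $\ell$-defect of $\chi$ is
\begin{equation}\label{defect}
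\nu_\ell(\Phi_e(q))\,c_e(\chi)+\sum_{j\ge1}c_{e\ell^j}(\chi).
\end{equation}
Second, expanding the degree polynomial in terms of Deligne--Lusztig characters gives, for each $i$, a maximal torus $\T$ with
\begin{equation}\label{torus}
{}^*R_\T^\G\chi\ne0\quad\text{and}\quad\rk_i\T\ge c_i(\chi).
\end{equation}
Third, a unipotent character in the $i$-Harish-Chandra series of $(\Lb,\lambda)$ has $c_i=\rk_iZ^\circ(\Lb)$.

We also need the following description of blocks \cite[Theorems 3.3 and 4.1]{CE99}; see also \cite{En08}.

\begin{theorem}[Cabanes--Enguehard]\label{CE}
Let $r\ge7$ be admissible and let $d$ be the order of $q$ modulo $r$. Let $\beta$ be an $r$-block of $G$ labelled by the $r'$-element $y$, with basic set $\cS(\beta)=\Irr(\beta)\cap\cE(G,y)$. Then $\beta=\bl_r(\lambda)^G$ for a $d$-cuspidal pair $(\Lb,\lambda)$ with $\lambda\in\cE(L,y)$, unique up to conjugacy. Moreover:
\begin{enumerate}
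\item[(a)] Each member of $\cS(\beta)$ is obtained from $\lambda$ by repeatedly taking constituents of Lusztig induction along a chain of $d$-split Levi subgroups.
\item[(b)] The pair $(C^\circ_{\Lb^*}(y),\lambda_u)$ is a unipotent $d$-cuspidal pair of $\Cb=C^\circ_{\G^*}(y)$. Up to the action of $C_{\G^*}(y)^F$, its series consists of the Jordan correspondents of $\cS(\beta)$. These satisfy $c_d=\rk_dZ^\circ(\Lb)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{hooks}
Let $\ell\ge5$, $\ell\neq p$, be good for a connected reductive group $\Cb$, and let $d=e\ell^m$. Let $\mathcal U$ be the series of a unipotent $d$-cuspidal pair $(\Lb,\lambda)$ of $\Cb$.
\begin{enumerate}
\item[(a)] Let $\M\supseteq\Lb$ be an $e$-split Levi subgroup and let $0\le j\le m$. Then $c_{e\ell^j}$ takes a single value on the union of $\mathcal U$ and the $d$-series of $(\Lb,\lambda)$ in $\M$.
\item[(b)] Suppose that $c_{d\ell^j}=0$ on $\mathcal U$ for all $j\ge1$. Let $r>\max(\ell,7)$ be a prime not dividing the order of the automorphism that $F$ induces on the based root datum of $\Cb$. Then $c_{dr^j}=0$ on $\mathcal U$ for all $j\ge1$.
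\end{enumerate}
\end{lemma}
\begin{proof}
The functions $c_i$ are sums of contributions from the central torus and from the $F$-orbits of simple components. The central torus does not affect (a), and in (b) it has no factor $\Phi_{dr^j}$. An orbit of length $h$ may be replaced by one component over $\mathbb F_{q^h}$, with each index $i$ replaced by $i/\gcd(i,h)$. This preserves the hypotheses, and $r\nmid h$ in (b). So we may assume that $\Cb$ is simple. In (a) the case $j=m$ follows from the third fact above, so we may assume $j<m$.

Suppose that $\Cb$ is classical. We work with general linear or unitary groups in type $A$. Then $c_i(\chi)$ is the number of $i$-hooks that can be removed successively from the partition or symbol of $\chi$. Here we use the usual Ennola twist for unitary groups, and cohooks of length $i/2$ for even $i$ in types $B$, $C$ and $D$.

Let $i=e\ell^j$. As $d/i$ is odd, removing one $d$-hook amounts to removing $d/i$ hooks of type $i$. Put $w=\rk_dZ^\circ(\Lb)$. Each of the $w$ corresponding torus factors of $\Lb$ contributes $1$ to $c_i(\lambda)$. Hence
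\[
c_i(\chi)=c_i(\lambda)+(d/i-1)w\qquad(\chi\in\mathcal U).
\]
The factors of $\M$ are a classical group and general linear or unitary groups over a field of degree prime to $\ell$. The same computation in each factor gives the same formula for $\M$. This proves (a).

If $w\ge\ell$, we can add a $d\ell$-hook and $w-\ell$ further $d$-hooks to the core. This gives a member of $\mathcal U$ with $c_{d\ell}>0$. So in (b) we have $w<\ell<r$, and there is no $dr^j$-hook.

Suppose that $\Cb$ is exceptional, including ${}^3D_4$. Then (b) is clear from the order polynomial. For (a) we may assume $\Lb\ne\Cb$, which forces $m=1$ and $j=0$. Let $\chi\in\mathcal U$, and let $\psi$ lie in the series in $\M$. By Lemma \ref{levi}(a), $\bl_\ell(\psi)^C=\bl_\ell(\chi)$. The unipotent characters in an $\ell$-block form one $e$-series \cite{CE94}. So $\chi$ and $\psi$ lie over the same $e$-cuspidal pair, and $c_e(\chi)=c_e(\psi)$.
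\end{proof}

\subsection{The auxiliary prime}\label{setup}
Let $\G$ be simple, of any isogeny type, and of type $B$, $C$, $D$ or $E$. Let $\ell\ge5$, $\ell\neq p$, be good for $\G$. Let $b$ be an $\ell$-block of $G$ with non-abelian defect groups, whose label $s$ is a $\{2,3,5\}$-element. This includes the quasi-isolated blocks \cite{Bo}. A classical group $\G$ then has rank at least $5$.

Say that a $\Phi_{e\ell^j}$-torus $\Sb$ \emph{belongs to} $b$ if some block of $C_G(\Sb)$ induces to $b$. In that case $\Sb^F_\ell$ lies in a defect group of $b$. By \eqref{torus} and Lemma \ref{levi}(a), for each $\chi\in\Irr(b)$ and $i=e\ell^j$ a $\Phi_i$-torus with $\rk_i\geq c_i(\chi)$ belongs to $b$.

Let $m$ be maximal such that a non-trivial $\Phi_{e\ell^m}$-torus belongs to $b$. Then $m\ge1$. Otherwise \eqref{defect}, applied to a height zero character, would show that a defect group lies in a torus. Put $d=e\ell^m$, and let $w$ be the largest value of $\rk_d$ on a $\Phi_d$-torus belonging to $b$.

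A \emph{top pair} of $b$ is a pair $(\Lb,c_L)$ such that $\Lb=C_\G(\Sb)$ for a $\Phi_d$-torus $\Sb$ with $\rk_d\Sb=w$, and $c_L$ is a block of $L$ with $c_L^G=b$. Fix one, and put
\[
\M=C_\G\bigl(Z^\circ(\Lb)_{\Phi_e}\bigr),\qquad c=c_L^M.
\]
Every torus that belongs to $c$ belongs to $b$, by transitivity of block induction. So $(\Lb,c_L)$ is also a top pair of $c$.

By Zsigmondy's theorem there is a prime $r$ modulo which $p$ has order $fd$. Then $q$ has order $d$ modulo $r$, and $r>f$ and $r\ge2\ell+1$. In particular $r$ is admissible. Put $R=\Sb^F_r$.

The subgroup $\M$ is proper, as the following description shows; see \cite[\S3]{BMM}. In classical types put $\varepsilon=(-1)^{d+1}$, $d_0=d/\gcd(2,d)$ and $e_0=e/\gcd(2,e)$. Up to isogeny, $\Lb$ and $\M$ have rational types
\begin{equation}\label{shape}
\prod_{i=1}^w\mathrm{GL}_{n_i}(\varepsilon q^{d_0})\times G'
\quad\text{and}\quad
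\prod_{i=1}^w\mathrm{GL}_{n_i\ell^m}(\varepsilon q^{e_0})\times G',
\end{equation}
with the same classical factor $G'$. In exceptional types we have $m=w=1$ and $e\in\{1,2\}$, the torus $Z^\circ(\Lb)$ has order polynomial $\Phi_e\Phi_d$, and $G$ has cyclic Sylow $r$-subgroups. In all cases $r\nmid|Z^\circ(\M)^F|$.

All characters of $b$, $c$ and $c_L$ lie in Lusztig series of $\{2,3,5,\ell\}$-elements, hence of $r'$-elements. For $\lambda\in\Irr(c_L)$ and $\Hb\in\{\G,\M\}$ put
\[
\beta_H(\lambda)=\bl_r(\lambda)^H,\qquad\cS_H(\lambda)=\cS(\beta_H(\lambda)).
\]

\begin{proposition}\label{aux}
Let $(\Hb,b_H)$ be $(\G,b)$ or $(\M,c)$.
\begin{enumerate}
\item[(a)] For $\lambda\in\Irr(c_L)$, the pair $(R,\bl_r(\lambda))$ is a maximal $\beta_H(\lambda)$-Brauer pair, and $\cS_H(\lambda)\subseteq\Irr(b_H)$.
\item[(b)] The top pairs of $b_H$ are conjugate in $H$.
\item[(c)] The blocks $b$ and $c$ have the same defect. There is a set $\Lambda\subseteq\Irr(c_L)$ with
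\[
\Irr_0(b)=\bigcup_{\lambda\in\Lambda}\cS_G(\lambda),\qquad
\Irr_0(c)=\bigcup_{\lambda\in\Lambda}\cS_M(\lambda).
\]
\item[(d)] A maximal $c$-Brauer pair $(Q,e_Q)$ is a maximal $b$-Brauer pair. Every automorphism of $G$ stabilising it stabilises $(\M,c)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $(\Lb_1,\lambda_1)$ be the $d$-cuspidal pair of $\bl_r(\lambda)$ in $\Lb$. It is also the pair of $\beta_H(\lambda)$. Since $d$-split Levi subgroups are $\ell$-local, Theorem \ref{CE}(a) and Lemma \ref{levi}(a) give $\bl_\ell(\lambda_1)^L=c_L$ and $\cS_H(\lambda)\subseteq\Irr(b_H)$. The maximality of $w$ now forces $(\Lb_1,\lambda_1)=(\Lb,\lambda)$. On $\cS_H(\lambda)$ we thus have $c_d=w$, and $c_{d\ell^j}=0$ for $j\ge1$ by the maximality of $m$.

Let $\lambda\in\cE(L,y)$ and $\Cb=C^\circ_{\G^*}(y)$. On a maximally split torus of $\Cb$ write $F=q\phi$. The $r$-part of $\phi$ lies in the Weyl group of $\G^*$. It fixes $y$, because $\phi$ normalises $\langle y\rangle$ and $r\nmid|\Aut\langle y\rangle|$. As $r$ does not divide the order of the component group of $C_{\G^*}(y)$, it lies in the Weyl group of $\Cb$. It also stabilises a base of $\Cb$, so it is trivial.

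Hence Lemma \ref{hooks}(b) applies. By \eqref{defect} for the prime $r$, every member of $\cS_G(\lambda)$ has $r$-defect $\nu_r(|R|)$. A basic set contains a character of height zero, so $\beta_G(\lambda)$ has defect groups of order $|R|$. Therefore $R=Z(L)_r$ and $(R,\bl_r(\lambda))$ is maximal. The claim for $M$ follows since $\beta_M(\lambda)^G=\beta_G(\lambda)$.

(b) Let $\chi\in\Irr_0(b_H)$. By Lemma \ref{levi}(b), ${}^*R_\Lb^\Hb\chi$ has a constituent $\lambda\in\Irr(c_L)$. Lemma \ref{levi}(a) for the prime $r$ gives
\begin{equation}\label{inside}
\chi\in\cS_H(\lambda).
\end{equation}
Any other top pair $(\Lb',c_{L'})$ yields in the same way a character $\lambda'\in\Irr(c_{L'})$ and a $\bl_r(\chi)$-Brauer pair $(Z(L')_r,\bl_r(\lambda'))$. This pair is maximal by its order, so it is conjugate to $(R,\bl_r(\lambda))$. A block with central defect group has a basic set of size one. Hence $(\Lb',\lambda')$ is conjugate to $(\Lb,\lambda)$, and (b) follows.

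(c) Apply Lemma \ref{hooks}(a) to $\Cb$ and its $e$-split Levi subgroup $C^\circ_{\M^*}(y)$. By Theorem \ref{CE}(b), each $c_{e\ell^j}$ with $j\le m$ is constant on $\cS_G(\lambda)\cup\cS_M(\lambda)$. Those with $j>m$ vanish there. By \eqref{defect}, all characters in this union have the same $\ell$-defect. Let $\Lambda$ consist of those $\lambda$ for which this defect is largest. Then (a) and \eqref{inside} give (c).

(d) Put $Z=Z(M)_\ell$. Since $Z\le Q$, we have $C_G(Q)\le M$, and the first assertion follows from (c). After conjugating in $M$ we may assume $(Z(L)_\ell,c_L)\le(Q,e_Q)$.

Let $g$ be an automorphism stabilising $(Q,e_Q)$. Then $Z^g\le Z(Q)\le L$, so $\Sb\le C_\G(Z^g)=\M^g$. The subpair of $(Q,e_Q)$ on $Z(L)_\ell Z^g$ gives a block of $(\Lb\cap\M^g)^F$ inducing to $c^g$. Since $\Lb\cap\M^g=C_{\M^g}(\Sb)$, this is a top pair of $c^g$.

By (b), $\Lb\cap\M^g$ is $M^g$-conjugate to $\Lb^g$. Comparing dimensions gives $\Lb\cap\M^g=\Lb$. As $\M$ is canonically determined by $\Lb$, we get $\M=\M^g$. Finally $c^g=c$, because $(Z,c)$ is the unique subpair of $(Q,e_Q)$ on $Z$.
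\end{proof}

\begin{lemma}\label{triangular}
Let $M_0$ be the image of $[\M,\M]_{\mathrm{sc}}^F$ in $M$. The basic set $\cE(M_0,r')$ has a unitriangular decomposition matrix in every $r$-block of $M_0$ below $\beta_M(\lambda)$. The characters of $M$ lying over $\cE(M_0,r')$ are those in $\cE(M,r')$.
\end{lemma}
\begin{proof}
The last assertion holds because $r\nmid|Z(\M^*)^F|\,|M:M_0|$. The blocks in question have defect groups conjugate to $R$. In classical types, $R$ is a product of cyclic groups, one in each factor $\mathrm{SL}_{n_i\ell^m}(\varepsilon q^{e_0})$ of \eqref{shape}. In exceptional types $R$ is cyclic. So each such block is a tensor product of blocks with cyclic or trivial defect groups.

A basic set of a cyclic block consists of one character from each vertex of the Brauer tree but one. Ordering it by distance from the omitted vertex makes the decomposition matrix unitriangular. This property passes to tensor products.
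\end{proof}

\section{Groups with one component}

In this section $\ell\geq5$, and $S$ is a simple group of Lie type in characteristic $p\ne\ell$, not of type $A$. We allow the Tits group. Such a group satisfies $(\dagger)$. Its Schur multiplier is a $\{2,3\}$-group, and field automorphisms of $\ell$-power order centralise the diagonal and graph automorphisms in $\Out(S)$.

\begin{theorem}\label{one}
Suppose that the Alperin--McKay conjecture holds for all groups whose non-abelian simple sections have order less than $|S|$. Then $S$ is numerically good.
\end{theorem}

The proof occupies the rest of this section.

\subsection{First reductions}
Let $B$ be a block of an $S$-group $Y\rhd G_0$. We use induction on $|Y:Z(Y)|$. Fong--Reynolds reduction is compatible with the Harris--Kn\"orr correspondence. So we may assume that $B$ covers a stable block of every normal subgroup containing $G_0$. Let $Q$ be a defect group of the block of $G_0$ below $B$.

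By $(\dagger)$ we have $Y/G_0=P\times E$, with $P$ an abelian $\ell$-group and $E$ an $\ell'$-group. Each character of $Z(Y)_\ell$ extends to a linear character of $P$. So factoring out $Z(Y)_\ell$ divides $k_0(B)$ and $k_0(B')$ by the same number. We may thus assume that $\ell\nmid|Z(Y)|$ and that $P$ is cyclic. If $Q$ is abelian, Lemma \ref{abelian} applied to the preimage of $E$ finishes the proof.

Assume that $Q$ is non-abelian. Then $S$ has type $B_n$, $C_n$ or $D_n$ with $n\ge5$, or $E_6$, $E_7$ or $E_8$, possibly twisted. Its Schur multiplier is generic, so $G_0$ is a quotient of $\G_{\mathrm{sc}}^F$. Put $\bar Y=Y/G_0Z(Y)$, and let $Y_1$ be the preimage of $[\bar Y,\bar Y]$ in $Y$. We choose a simple algebraic group $\G$ as follows.

If $\bar Y$ is abelian, take $\G=\G_{\mathrm{sc}}$. Otherwise the type is $D_n$ or $E_6$, and $Z_1=[Z(\G_{\mathrm{sc}}^F),Y]$ has order $2$ or $3$, respectively. It maps trivially to $G_0$, as $Z(G_0)$ is central in $Y$. Take $\G=\G_{\mathrm{sc}}/Z_1$, which is $\mathrm{SO}_{2n}$ or the adjoint group of type $E_6$. Then $G=\G^F$ induces exactly $[\bar Y,\bar Y]$ in $\Out(S)$. This group is cyclic. After adjoining a square or cube root of a central element to $Y$, which changes neither $k_0(B)$ nor $k_0(B')$, the map to $G_0$ gives a homomorphism $G\to Y_1$.

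In both cases $Y_1$ is the product of $Z(Y)$ and the image of $G$, and $Y/Y_1$ is abelian. Let $b$ be the block of $Y_1$ below $B$. Fixing its central character, we identify $b$, its characters and its Brauer pairs with those of a block of $G$. We make the same identification for Levi subgroups. An element of $Y$ then acts as an automorphism of $G$ followed by multiplication with a linear character of order at most $3$. So $Y$ respects all constructions of Section \ref{lie}, and the proof of Proposition \ref{aux}(d) applies to its elements.

The linear characters of $Y/Y_1$ permute the blocks covering $b$ transitively, and likewise the blocks covering $b'$. These two sets of blocks have the same size. It therefore suffices to prove
\begin{equation}\label{goal}
k_0(Y\mid b)=k_0(N_Y(Q)\mid b').
\end{equation}

\begin{lemma}\label{criterion}
Let $(Q,e_Q)$ be a maximal $b$-Brauer pair, and let $N_Y(Q,e_Q)\le H\le Y$ with $G_0\not\le H$. Let $c^+$ be the block of $H\cap Y_1$ with maximal Brauer pair $(Q,e_Q)$, and suppose that it is $H$-stable. Then \eqref{goal} holds provided that
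\begin{equation}\label{equal}
|\Irr(J\mid\Irr_0(b))|=|\Irr(J\cap H\mid\Irr_0(c^+))|\quad\text{for all }Y_1\le J\le Y.
\end{equation}
\end{lemma}
\begin{proof}
We have $Y=Y_1H$ by the Frattini argument. Let $Y_2/Y_1$ be the $\ell'$-part of $Y/Y_1$, so that $Y/Y_2\cong P$ is cyclic. A character of $Y_2$ extends to its stabiliser. So the numbers in \eqref{equal} for $J\ge Y_2$ determine, by induction on $|J|$, how many members of $\Irr(Y_2\mid\Irr_0(b))$ are $J$-invariant. The same holds for $H$. By \eqref{height} we get $k_0(Y\mid b)=k_0(H\mid c^+)$.

The conjecture holds for $H$ and $N_H(Q)$ by hypothesis. Hence $k_0(H\mid c^+)$ equals $k_0(N_H(Q)\mid(c^+)')$. By Fong--Reynolds reduction, both this number and the right side of \eqref{goal} equal $k_0(N_Y(Q,e_Q)\mid e_Q)$.
\end{proof}

\subsection{Reduction to quasi-isolated blocks}
Let $s$ label the block of $\G_{\mathrm{sc}}^F$ below $b$. Suppose that $s$ is not quasi-isolated. Then the minimal $F$-stable Levi subgroup $\Lb^*$ containing $C^\circ(s)C(s)^F$ is proper. Let $\G_{\mathrm{sc}}\to\tilde\G$ be a regular embedding.

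We use Ruhstorfer's equivariant form \cite[Theorems B and D]{RuJ} of the Bonnaf\'e--Rouquier equivalence \cite{BDR}. It provides a Levi subgroup $\Lb$ dual to $\Lb^*$ and an abelian group $\mathcal A=\langle F_0,\sigma\rangle$ of automorphisms stabilising $\Lb$, with these properties.
\begin{itemize}
\item The group $\tilde G\rtimes\mathcal A$ induces all automorphisms of $\G_{\mathrm{sc}}^F$ that fix the union of blocks labelled by $s$.
\item The natural diagonal action of $\tilde L$ on the Bonnaf\'e--Rouquier bimodule extends to $\tilde L\mathcal A$.
\item Corresponding blocks have a common defect group $Q$. A local bimodule gives a Morita equivalence between their Brauer correspondents, and its diagonal action extends to the stabiliser of $Q$ and the block in $\tilde L\mathcal A$.
\end{itemize}
We need these extensions only over $K$. In \cite{RuJ} they are stated over $\OO$ when $\sigma$ has order prime to $\ell$. That assumption serves to extend a $\sigma$-stable module along the cyclic group $\langle\sigma\rangle$, which is always possible over $K$.

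Let $\hat Y$ be the fibre product of $Y$ and $\tilde G\mathcal A/Z(\tilde G)$ over $\Aut(S)$. It contains $Y_1$ as a normal subgroup with abelian quotient. The kernel of $\hat Y\to Y$ is central and meets $Y_1$ trivially. So replacing $Y$ by $\hat Y$ multiplies both sides of \eqref{goal} by the order of this kernel.

Let $Y_L\le\hat Y$ be the preimage of $\tilde L\mathcal A/Z(\tilde G)$. As $Z(\tilde G)$ acts trivially in the diagonal actions, both bimodules pull back to $Y_L$ and its local subgroup. By Marcus's theorem \cite[Theorem 3.4]{Mar} they induce graded Morita equivalences over $K$. These preserve the ratios $\chi(1)/\theta(1)$ in \eqref{height}.

At the level of $Y_1$ the induced bimodules are the global and local Bonnaf\'e--Rouquier bimodules for $\G$ itself, since Deligne--Lusztig varieties are compatible with isogenies up to induction. So they come from Morita equivalences over $\OO$ between $b$ and a block $c$ of $Y_L\cap Y_1$, and between $b'$ and $c'$. Such equivalences preserve heights. Therefore
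\[
k_0(\hat Y\mid b)=k_0(Y_L\mid c),\qquad
k_0(N_{\hat Y}(Q)\mid b')=k_0(N_{Y_L}(Q)\mid c').
\]
The right sides agree, because the conjecture holds for $Y_L$ and its subgroups. This proves \eqref{goal}.

We may now assume that $s$ is quasi-isolated. It then has order at most $6$ by \cite{Bo}, so the label of $b$ in $\G^*$ is a $\{2,3,5\}$-element.

\subsection{Good primes}
Suppose that $\ell$ is good for $\G$, and use the notation of \S\ref{setup}. The prime $r$ does not divide $|\Out(S)|$. So $Z(Y)_r$ is a direct factor of $Y$, and we may assume it is trivial.

The abelian group $Y/Y_1$ has a normal subgroup of prime power order with cyclic quotient. Indeed its odd part is cyclic, except possibly in type $E_6$ when it contains a diagonal automorphism of order $3$. In that case its $3'$-part is cyclic, since the graph automorphism inverts the diagonal one.

Put $H=N_Y(\M,c)$. By Proposition \ref{aux}(d) it contains $N_Y(Q,e_Q)$. We have $M=C_G(Z(M)_\ell)$, so a unique block $c^+$ of $H\cap Y_1$ covers $c$, and it induces to $b$. Since $b$ and $c$ have the same defect, $(H\cap Y_1)/MZ(Y)$ is an $\ell'$-group. Hence $\Irr_0(c^+)$ is the set of all characters over $\Irr_0(c)$.

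We verify \eqref{equal}. The argument is the same for each $J$, so we take $J=Y$. Put
\[
N=N_Y(\Lb,c_L)\le H,\qquad N_\lambda=N_Y(\Lb,\lambda)\quad(\lambda\in\Lambda).
\]
By Proposition \ref{aux}(a) and the conjugacy of maximal Brauer pairs, the $Y$-orbits on the blocks $\beta_G(\lambda)$ correspond to the $N$-orbits on $\Lambda$. So do the $H$-orbits on the blocks $\beta_M(\lambda)$. The respective stabilisers are $Y_1N_\lambda$ and $MN_\lambda$.

The group $N_\lambda/LZ(Y)$ is an extension of the inertial quotient of $\beta_G(\lambda)$ by a subgroup of $Y/Y_1$, so it is an $r'$-group. Counting Brauer characters at the prime $r$, we obtain
\begin{align*}
|\Irr(Y_1N_\lambda\mid\cS_G(\lambda))|
&=l(Y_1N_\lambda\mid\beta_G(\lambda))&&\text{by Lemma \ref{basic}(a),}\\
&=l(N_\lambda\mid\bl_r(\lambda))&&\text{by Lemma \ref{weights},}\\
&=l(MN_\lambda\mid\beta_M(\lambda))&&\text{by Lemma \ref{weights},}\\
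&=|\Irr(MN_\lambda\mid\cS_M(\lambda))|&&\text{by Lemmas \ref{basic}(b) and \ref{triangular}.}
\end{align*}
Sum over the $N$-orbits on $\Lambda$. Proposition \ref{aux}(c) and Clifford theory give \eqref{equal}, and Lemma \ref{criterion} gives \eqref{goal}.

\subsection{The prime $5$ for $E_8(q)$}
In this remaining case $Y/Y_1$ is cyclic and centralisers of semisimple elements are connected. We use the classification of quasi-isolated $5$-blocks in \cite{En00} and \cite[Theorem 1.2 and \S6]{KM}.

Since $Q$ is non-abelian, $b$ is attached to a pair $(\T,\theta)$. Here $\T$ is a Sylow $\Phi_e$-torus, which is a maximal torus, and $\theta\in\Irr(T)$ is dual to $s$. We have $\T=C_\G(T_5)$, and $(T_5,\bl_5(\theta))$ is a $b$-Brauer pair. We may take $Q$ to be a Sylow $5$-subgroup of $N_G(\T,\theta)$. It has order $|C_{G^*}(s)|_5$, and all other blocks labelled by $s$ have smaller defect.

The group $T_5$ has the form $\Omega/5^a\Omega$ for a $\mathbb Z_5$-lattice $\Omega$ on which $W=N_G(\T)/T$ acts faithfully. An element of order $5$ in $W$ cannot act quadratically on $T_5$, since $(\zeta_5-1)^2$ is not divisible by $5$. So every abelian normal subgroup of $Q$ lies in $T_5$, and $T_5$ is characteristic in $Q$. Therefore $H=N_Y(\T,\theta)$ contains $N_Y(Q,e_Q)$. The block $c^+$ is the unique block of $H\cap Y_1$ over $\theta$.

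Every $\vartheta\in\Irr(T)$ has a canonical extension to its stabiliser. To see this, let $y$ be dual to $\vartheta$. As $E_8$ is simply laced, the dual of $C_{\G^*}(y)$ is an $F$-stable subgroup $\Hb\supseteq\T$ of $\G$. The character $\vartheta$ extends uniquely to a linear character of $\Hb^F$ that is trivial on unipotent elements. Moreover $N_G(\T,\vartheta)=N_{\Hb^F}(\T)$.

It follows that $\Irr_0(c^+)$ is $H$-equivariantly parametrised by the $W_\theta$-orbits of pairs
\begin{equation}\label{param}
(\theta\mu,\eta),\qquad\mu\in\Irr(T_5),\quad\eta\in\Irr(W_{\theta\mu}),\quad5\nmid|W_\theta:W_{\theta\mu}|\,\eta(1).
\end{equation}

On the other side, $\Irr_0(b)$ consists of the characters in $\cE_5(G,s)$ of defect $\nu_5(|C_{G^*}(s)|)$. Their Jordan parameters are the pairs $(st,\psi)$ in which the $5$-element $t$ centralises a Sylow $5$-subgroup of $C_{G^*}(s)$, and $\psi$ is unipotent of degree prime to $5$.

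By Malle's results \cite[\S\S5--7]{Mal}, such elements $t$ can be chosen in $T^*_5$, uniquely up to $W_\theta$. Also, $\psi$ has degree prime to $5$ exactly when it lies in the principal $e$-series and its label $\eta$ in the relative Weyl group has degree prime to $5$. So $\Irr_0(b)$ is parametrised by \eqref{param} as well. This parametrisation is equivariant by \cite[Theorems 3.1 and 3.4]{CS13}.

Thus $\Irr_0(b)$ and $\Irr_0(c^+)$ are isomorphic sets for the cyclic group $Y/Y_1$, which implies \eqref{equal}. This completes the proof of Theorem \ref{one}.\qed

\section{On the Alperin--McKay conjecture}

\subsection{Primes greater than $3$}
\begin{theorem}\label{main}
The Alperin--McKay conjecture holds for all finite groups and all primes $\ell\ge5$.
\end{theorem}
\begin{proof}
The iAM-condition holds for $\ell\geq5$ in the following cases:
\begin{itemize}
\item alternating groups, and groups of Lie type in characteristic $\ell$ \cite[Corollary 8.3 and Theorem 8.4]{Sp};
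\item sporadic groups \cite{Br};
\item groups of type $A$ in characteristic different from $\ell$ \cite[Theorem C]{RuQ}.
\end{itemize}
Every other non-abelian simple group satisfies $(\dagger)$ and is covered by Theorem \ref{one}.

We show by induction on $n_0$ that the conjecture holds for all groups whose non-abelian simple sections have order at most $n_0$. By the induction hypothesis and Theorem \ref{one}, each of the remaining simple groups of order at most $n_0$ is numerically good. Theorem \ref{reduction} completes the induction.
\end{proof}

Together with \cite{Ru2}, this proves the conjecture for every prime other than $3$.

\subsection{Almost abelian defect groups}
Following \cite{RuQ}, a subgroup $D\le X$ is \emph{almost abelian} if its image modulo the hypercentre $Z_\infty(X)$ is abelian. This property is inherited by subgroups of $X$ and of $D$.

\begin{proposition}\label{three}
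For every prime $\ell$, the Alperin--McKay conjecture holds for every block $B$ of $X$ whose defect group $D$ is almost abelian.
\end{proposition}
\begin{proof}
Put $Z=O_\ell(Z_\infty(X))$. Then $[D,D]\le Z$, and $X/C_X(Z)$ is an $\ell$-group. By Fong--Reynolds reduction and induction, we may assume that $B$ covers a stable block of $C_X(Z)$. Then $X=C_X(Z)D$, so $[D,D]\lhd X$.

Let $V$ afford a character in $\Irr_0(B)$, and let $i$ be a source idempotent. The $KD$-module $iV$ has dimension prime to $\ell$, so it has a linear constituent. The normal subgroup $[D,D]$ therefore has non-zero fixed points on $V$, and so acts trivially. The same holds for the Brauer correspondent $B_D$.

By \cite[Theorem 9.10]{Na}, $B$ and $B_D$ each dominate a unique block modulo $[D,D]$. These two blocks are Brauer correspondents with abelian defect group $D/[D,D]$. Their height zero characters are those of $B$ and $B_D$. Lemma \ref{abelian} with $N=X/[D,D]$ finishes the proof.
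\end{proof}

\end{document}
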